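\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mbf}{\mathbf}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ctens}{\widehat{\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\HT}{HT}
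\DeclareMathOperator{\ES}{ES}

\title[Overconvergent eigenforms of arbitrary slope]{Overconvergent eigenforms of arbitrary slope on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a system of Hecke eigenvalues in the completed cohomology of a Shimura variety of Hodge type comes from an overconvergent automorphic form, in every weight compatible with its Hodge--Tate--Sen weights. Nothing is assumed about slopes or about the Galois representation at $p$. The group must be quasi-split at $p$, and the residual eigensystem must satisfy standard hypotheses, which we check for generic eigensystems on Siegel varieties and simple unitary Shimura varieties. This is the converse to Gouv\^ea's conjecture, which Pan obtained for modular curves from the $p$-adic local Langlands correspondence. Our substitute for that correspondence is a theorem attaching nilpotent Higgs fields on the Fargues--Fontaine curve to Iwasawa modules with an infinitesimal character.
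\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a Shimura variety of dimension $d$ for a group $G$, and let $V$ be an algebraic representation of $G$ of regular highest weight. The Hecke eigenvalues of a cuspidal representation of this weight can be sought in two places.

\medskip

\textbf{Topological:} in the middle cohomology $H^d(X,V)$.

\medskip

\textbf{Holomorphic:} in the global sections of an automorphic vector bundle.

\medskip

The Eichler--Shimura map projects the first space onto the second, and in the absence of endoscopy no system of eigenvalues is lost.

Both spaces have $p$-adic enlargements. The first becomes Emerton's completed cohomology, whose eigensystems are expected to fill out entire Galois deformation spaces. The second becomes the space of overconvergent forms. For Shimura curves, Chojecki, Hansen and Johansson \cite{chj} described overconvergent forms as functions on a small piece of the perfectoid curve at infinite level. They asked how the topological and holomorphic spaces are related, and, building on \cite{ais}, compared them over the eigencurve. There are now comparisons in higher dimension as well (\cite{drw,bcgp}). However, the eigensystems of finite slope form a thin part of a deformation space, and away from them there is no compact operator with which to produce eigenvectors. Is any $p$-adic eigensystem lost on passing to overconvergent forms?

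For modular curves this question goes back to Gouv\^ea. He conjectured that the Galois representation $\rho$ of an overconvergent eigenform of weight $k$ has Hodge--Tate--Sen weights $0$ and $k-1$, and suggested that the converse should hold too; see the introduction of \cite{pan}. The conjecture was proved by Pan \cite{pan} and by Howe \cite{howe}. Pan also proved the converse when $\rho|_{G_{\Qp}}$ is irreducible, using Emerton's local-global compatibility and Colmez's Kirillov model. These tools are particular to $\mathrm{GL}_2(\Qp)$. The goal of this paper is to prove the converse for Shimura varieties of arbitrary rank.

\subsection{Overconvergent eigenforms}\label{sec:main}

Fix a Shimura datum of Hodge type whose group $G$ is quasi-split at $p$, and a neat tame level $K^p$. Let $L/\Qp$ be a large finite extension, with integers $\oo$ and residue field $\mb{F}$. Let $B=TN$ be a Borel subgroup of $G_{\Qp}$, and let $Z$ be the centre of $U(\g_L)$. For a maximal ideal $\mf{m}$ of the spherical Hecke algebra over $\oo$, put
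\[
\Pi=\widetilde{H}^d(K^p,L)_{\mf m},\qquad \pi_\lambda=\varinjlim_{K_p}H^d(X_{K^pK_p},V_\lambda^\vee)_{\mf m},
\]
where $V_\lambda$ has highest weight $\lambda$. Let $\T$ be the completed Hecke algebra acting on $\Pi$. An eigensystem occurring in $\pi_\lambda$, with $\lambda$ regular, is called \emph{classical of weight $\lambda$}. We make three hypotheses.

\begin{enumerate}
\item[(H1)] For all small $K_p$, the maps $H^i_c(X_{K^pK_p},\mb F)_{\mf m}\to H^i(X_{K^pK_p},\mb F)_{\mf m}$ are bijective, and both sides vanish for $i\neq d$.
\item[(H2)] There are a complete Noetherian local subalgebra $\T_0\subseteq\T$ and a homomorphism $\zeta:Z\to\oo((\Spf\T_0)^{\rm rig})$ whose value at every classical eigensystem of weight $\lambda$ is the infinitesimal character of $V_\lambda$.
\item[(H3)] For regular $\lambda$, every irreducible constituent of $\pi_\lambda\otimes\overline{L}$ under the Hecke algebra and $G(\Qp)$ occurs in the holomorphic forms of the corresponding weight.
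\end{enumerate}

The first is the usual consequence of $\mf m$ being generic and non-Eisenstein. The second follows from the existence of Galois representations, and the value $\zeta_x$ of $\zeta$ at an eigensystem $x$ then records its Hodge--Tate--Sen weights (\cite{dps,pq}). The third excludes the endoscopic loss already mentioned. In \S\ref{sec:ex} we check all three for generic $\mf m$ on Kottwitz's unitary varieties, and for generic $\mf m$ with irreducible residual representation on Siegel varieties of any genus.

\begin{theo}\label{thm:main}
Assume {\rm (H1)--(H3)}. Let $x:\T\to L$ be any eigensystem with $\Pi[x]\neq0$, and let $\lambda\in\mf t_L^*$ be any weight whose Verma module has infinitesimal character $\zeta_x$. Then there is a nonzero overconvergent automorphic form of weight $\lambda$ and tame level $K^p$ on which the spherical Hecke operators act through $x$.
\end{theo}

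The weights $\lambda$ in question form one orbit under the Weyl group. Thus every $p$-adic eigensystem is overconvergent, once for each admissible ordering of its Sen weights. The forms we produce are sections on a neighbourhood of a fibre of the Hodge--Tate period map (Definition \ref{def:oc}). We give no bound for the radius of this neighbourhood or for the level at $p$.

\subsection{Highest weight vectors and the Fargues--Fontaine curve}

Most of the work goes into a statement of pure representation theory, valid for every prime $p$ and every quasi-split group over $\Qp$.

\begin{theo}[Theorem \ref{thm:local}]
Let $\Pi$ be an admissible unitary Banach representation of $G(\Qp)$ whose dual is free over the Iwasawa algebra of an open subgroup. Suppose that a commutative algebra $\T$ acts on $\Pi$, and that $Z$ acts through rigid analytic functions on a Noetherian subalgebra $\T_0$. If $\Pi[x]\neq0$, then $\Pi[x]$ contains a locally analytic highest weight vector of every weight $\lambda$ with infinitesimal character $\zeta_x$.
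\end{theo}

Classical eigenspaces have highest weight vectors, and classical vectors are dense. The difficulty is that having a highest weight vector is not visibly a closed condition on $x$. We make it one by considering only vectors which oscillate rapidly in a direction $Y\in\g^*$, where $Y$ is regular nilpotent and in general position with respect to $B$. Such highest weight vectors turn out to be the functionals on a \emph{coherent} sheaf (Theorem \ref{thm:finite}).

The source of this finiteness is the following. The subgroups $K^{p^n}$ of a small compact open subgroup $K$ become commutative as $n\to\infty$. In the limit, an Iwasawa module has a support, whose points are $\g^*$-valued sections of $\oo(1)$ on Fargues--Fontaine curves. We show that an infinitesimal character forces these Higgs fields to be nilpotent along the whole curve (Theorem \ref{thm:nilp}). Their Taylor expansions at one point then give $\dim B$ equations, which is exactly as many as finiteness requires. To deduce Theorem \ref{thm:main}, we apply an Eichler--Shimura map to analytic families of highest weight vectors and take a leading term at $(x,\lambda)$.

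Several ideas are borrowed. Sorgdrager \cite{sor} played the Casimir operator off against several radii of analyticity in order to bound Gelfand--Kirillov dimensions for $\mathrm{GL}_2$; Theorem \ref{thm:nilp} can be seen as a version of his relations which is exact rather than graded. The use of algebraic vectors to control infinitesimal characters follows \cite{dps}. The oscillating characters are those of Rodier \cite{rod} and M\oe glin--Waldspurger \cite{mw}, and the use of a generic Borel subgroup recalls the proof of Casselman's theorem in \cite{bb}. Our Eichler--Shimura map is built as in \cite{chj}, with analytic functions in place of distributions, as in \cite{rc1}.

\subsection{Notation, conventions and an outline of the paper}

Valuations are normalized by $v(p)=1$, and the valuation of a vector is the minimum of those of its coordinates. We write $\varpi$ for a uniformizer of $L$. Our conclusions are insensitive to finite extensions of $L$, so we enlarge it freely; in particular it splits $G$. Lie algebras are denoted by gothic letters, $2\rho$ is the sum of the positive roots, and $W$ is the absolute Weyl group. Modules over Iwasawa algebras are right modules. We fix an isomorphism $\psi:\Qp/\Zp\to\mu_{p^\infty}$.

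In \S\S\ref{sec:iw}--\ref{sec:hw}, $G$ is any quasi-split connected reductive group over $\Qp$. Section \ref{sec:iw} proves the nilpotence theorem, and \S\ref{sec:hw} constructs highest weight vectors. Shimura varieties return in \S\ref{sec:es}. An appendix constructs the element $Y$.

\section{Iwasawa modules with an infinitesimal character}\label{sec:iw}

\subsection{Norms}

Choose a basis $x_1,\dots,x_D$ of $\g$ containing a basis of $\n$, and let $\mf L$ be its $\Zp$-span. We use the coordinates $X_i=X(x_i)$ on $\g^*$. After scaling the basis, we may assume that $[\mf L,\mf L]\subseteq p^3\mf L$ and that $\mf L$ consists of matrices divisible by $p^3$ in some faithful representation. We allow ourselves to scale it further. Put $K_n=\exp(p^n\mf L)$, and let $\mb K_n$ be the corresponding affinoid subgroup of $G^{\rm an}$, a closed polydisc. Put $g_i=\exp(x_i)$ and $b_i=g_i-1$.

Let $R$ be an affinoid $L$-algebra with a ring of definition $R^+$ topologically of finite type over $\oo$, and give it the $\varpi$-adic valuation $v$. The ring $\Lambda_R=R^+[[K_0]]$ consists of all series $\sum a_\alpha b^\alpha$ with $a_\alpha\in R^+$. For $0<s<1$ put
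\[
v_s\Big(\sum a_\alpha b^\alpha\Big)=\min_\alpha\big(v(a_\alpha)+s|\alpha|\big),
\]
and let $D_{R,s}$ be the completion of $\Lambda_R[1/p]$. By \cite[\S4]{st}, this is a Noetherian Banach algebra, and its graded ring is a commutative polynomial ring over $\gr R$ in the symbols of the $b_i$. It contains $U(\g)$ via $x_i=\log g_i$, and $Z$ is central in it. Every $k\in K_m$ is a $p^m$-th power in $K_0$, so the binomial theorem gives
\begin{equation}\label{eq:deep}
v_s(k-1)\geq\min_{0\leq i\leq m}(m-i+p^is).
\end{equation}

Let $\M$ be a finitely generated $\Lambda_R$-module without $p$-torsion. Fix a presentation $\M=F/F_1$ with $F$ finite free, and give $\M$ the quotient valuations $v_s$. Put $\M_s=\M\otimes_{\Lambda_R}D_{R,s}$. The next lemma is a form of \cite[\S5]{sor}.

\begin{lemm}\label{lem:basis}
There are $s_0>0$, elements $e_j\in\M$ and integers $k_j\geq0$ such that, for every $s\leq s_0$, the $e_j$ form an orthogonal basis of $\M_s$ over $L$ with $v_s(e_j)=sk_j$. The map $\M\to\M_s$ is an isometric injection, and the expansion of an element of $\M$ in the $e_j$ does not depend on $s$.
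\end{lemm}

\begin{proof}
Write a bar for reduction modulo $\varpi$, and $\ord$ for the $b$-adic order. Lift an $\mb F$-basis of $R^+/\varpi$ to $R^+$. A \emph{monomial} of degree $|\alpha|$ is the product of one of these lifts, a basis vector of $F$, and $b^\alpha$. Choose finitely many $\nu_i\in F_1$ such that the leading forms of the $\bar\nu_i$ generate $\gr\bar F_1$. Choose $s_0$ so small that $v_s(\nu_i)=s\ord\bar\nu_i$ for $s\leq s_0$. Choose monomials $e_j$, of degrees $k_j$, which give a basis of $\gr\bar F/\gr\bar F_1$. Let $F_2\subseteq F$ consist of the series involving only the $e_j$.

Given $f\in F$, division modulo $\varpi$ gives $\bar f=\bar f_2+\sum\bar\nu_i\bar q_i$ with $\bar f_2\in\bar F_2$, where $\ord\bar f_2$ and $\ord\bar\nu_i+\ord\bar q_i$ are at least $\ord\bar f$. Lift $\bar f_2$ and the $\bar q_i$ without introducing terms of lower degree. Then $f_2$ and the $\nu_iq_i$ have $v_s\geq s\ord\bar f\geq v_s(f)$, and the remainder is divisible by $\varpi$. Iterating, we see that $f$ is congruent modulo $F_1$ to an element of $F_2$ of valuation at least $v_s(f)$.

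Both $F_1$ and $F_2$ are saturated in $F$, and $\bar F_1\cap\bar F_2=0$. Hence $F_1\cap F_2=0$. So $F=F_1\oplus F_2$, and this decomposition is orthogonal for every $s\leq s_0$. Now invert $p$ and complete.
\end{proof}

For $q\in\Zp[[K_0]]$ let $o_s(q)=\inf_{m\neq0}(v_s(mq)-v_s(m))\in[0,\infty]$ be the valuation of $q$ as an operator on $\M_s$. If $e_jq=\sum_l c_{jl}e_l$, then
\begin{equation}\label{eq:concave}
o_s(q)=\inf_{j,l}\big(v(c_{jl})+s(k_l-k_j)\big),
\end{equation}
which is a concave function of $s\in(0,s_0]$.

\subsection{A commutative limit}

Let $\Gamma=\mb Z[1/p]^D$, written multiplicatively with elements $h^u=h_1^{u_1}\cdots h_D^{u_D}$. Let $A$ be the $p$-adic completion of $\Zp[\Gamma]$. Since $\mb F_p[\Gamma]$ is perfect, $A$ is its ring of Witt vectors, with Frobenius $\varphi(h^u)=h^{pu}$.

For $q\in\Qp[\Gamma]$ and $n$ large, define $q_n\in\Qp[K_0]$ by extending $h^u\mapsto g_1^{p^nu_1}\cdots g_D^{p^nu_D}$ linearly. For $r>0$ put
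\[
w_r(q)=\liminf_{n\to\infty}\,o_{r/p^n}(q_n).
\]
The group $K_m/K_{2m}$ is abelian, so \eqref{eq:deep} gives
\begin{equation}\label{eq:asym}
v_{r/p^n}\big((qq')_n-q_nq'_n\big)\longrightarrow\infty.
\end{equation}
Hence $w_r(qq')\geq w_r(q)+w_r(q')$. Clearly $w_r$ is ultrametric and nonnegative on $\Zp[\Gamma]$, and $w_r(pq)=1+w_r(q)$. It therefore extends to $A[1/p]$. Let $\widetilde w_r(q)=\lim_k w_r(q^k)/k\geq w_r(q)$ be the associated spectral valuation.

By \eqref{eq:concave}, $w_r(q)$ and $\widetilde w_r(q)$ are concave in $r\in(0,\infty)$. In particular, each is either identically $\infty$ or finite and continuous. Since $(\varphi q)_n=q_{n+1}$, we also have $\widetilde w_r(\varphi q)=\widetilde w_{pr}(q)$. These two properties determine the shape of $\widetilde w_r$.

\begin{prop}\label{prop:witt}
If $q=\sum_{i\geq0}p^i[\bar q_i]$ is the Teichm\"uller expansion of $q\in A$, then
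\[
\widetilde w_r(q)=\min_i\big(i+\widetilde w_r([\bar q_i])\big).
\]
\end{prop}

\begin{proof}
Put $f_i(r)=\widetilde w_r([\bar q_i])$. As $\varphi[\bar q_i]=[\bar q_i]^p$, we have $f_i(pr)=pf_i(r)$. As $f_i$ is concave and nonnegative, $f_i(r)/r$ is nonincreasing. So $f_i(r)/r$ is a constant $c_i\in[0,\infty]$.

The ultrametric inequality gives $\widetilde w_r(q)\geq\min_i(i+c_ir)$, which settles the case where all $c_i$ are infinite. Otherwise the minimum is attained at a single index for all but countably many $r$. Equality holds for those $r$, and hence for all $r$ by continuity.
\end{proof}

\subsection{Nilpotent Higgs fields}

Let $C$ be a complete algebraically closed extension of $L$. The formula
\[
v_{\rm G}\Big(\sum p^i[c_i]\Big)=\min_i\big(i+v(c_i^\sharp)\big)
\]
defines a multiplicative valuation on $W(\oo_{C^\flat})[1/p]$ (\cite[\S1.4]{ff}). Let $\mbf B_C$ be the completion. Fontaine's map extends to $\theta:\mbf B_C\to C$, and $v(\theta f)\geq v_{\rm G}(f)$.

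\begin{defi}
A \emph{point of $\M$ of level $r$} is a continuous homomorphism $\xi:A\to\oo_C$ such that $v(\xi(q))\geq w_r(q)$ for all $q$.
\end{defi}

Such a point gives elements $\epsilon_i=(\xi(h_i^{1/p^l}))_{l\geq0}$ of $\oo_{C^\flat}$. They are congruent to $1$ modulo the maximal ideal, because $w_r(h_i-1)\geq\min(r,1)$ by \eqref{eq:deep}. We may therefore define
\[
\mbf X_\xi=(\log[\epsilon_1],\dots,\log[\epsilon_D])\in\g^*\otimes\mbf B_C.
\]
Its coordinates are sections of $\oo(1)$ on the Fargues--Fontaine curve of $C^\flat$, although we will not need this interpretation.

We say that $\M$ has \emph{infinitesimal character} $\zeta:Z\to R$ if every $z\in Z$ acts on $\M_s$ as $\zeta(z)$, for all small $s$.

\begin{theo}\label{thm:nilp}
Suppose that $\M$ has an infinitesimal character. Then $P(\mbf X_\xi)=0$ for every point $\xi$ of $\M$ and every homogeneous $P\in\mathrm{Sym}(\g)^G$ of degree $e>0$.
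\end{theo}

\begin{proof}
Let $r$ be the level of $\xi$. Put $\ell_k=\big((h_i^{p^k}-1)/p^k\big)_i$ and $q^{(k)}=P(\ell_k)\in\Qp[\Gamma]$. We first show that $w_r(q^{(k)})\to\infty$ as $k\to\infty$.

Work with the valuation $v_{r/p^n}$, for which $g_i^{p^n}-1$ has valuation at least $\min(r,1)$. The valuation of $p^nx_i=\log g_i^{p^n}$ is then bounded below independently of $n$, and $(\ell_{k,i})_n\to p^nx_i$ as $k\to\infty$, uniformly in $n$. Let $z\in Z$ be the symmetrization of $P$. For any ordering of the factors, $P(p^nx_1,\dots,p^nx_D)$ differs from $p^{ne}z$ by $p^{ne}$ times a fixed element of $U(\g)$ of degree less than $e$. This difference has valuation at least $n-O(1)$. Moreover $p^{ne}z$ acts as $p^{ne}\zeta(z)$, which tends to zero with $n$. Together with \eqref{eq:asym}, this proves the assertion.

Now let $\tilde\xi:A\to W(\oo_{C^\flat})$ be the map $h^u\mapsto[\epsilon^u]$. It preserves Teichm\"uller representatives, and $\theta\circ\tilde\xi=\xi$. As $\xi$ is multiplicative, we have $v\circ\xi\geq\widetilde w_r$. So for $q=\sum p^i[\bar q_i]$, Proposition \ref{prop:witt} gives
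\[
v_{\rm G}(\tilde\xi(q))=\min_i\big(i+v(\xi[\bar q_i])\big)\geq\widetilde w_r(q)\geq w_r(q).
\]
The inequality persists on $A[1/p]$. Therefore $P(\mbf X_\xi)=\lim_k\tilde\xi(q^{(k)})=0$.
\end{proof}

\section{Highest weight vectors}\label{sec:hw}

\subsection{Oscillating characters}

Let $P_1,\dots,P_\ell$ be homogeneous generators of $\mathrm{Sym}(\g)^G$, with integral coefficients in our basis and of degrees $d_1,\dots,d_\ell$. Write
\[
P_i(Y+X)=\sum_{j=0}^{d_i}P_i^{(j)}(Y;X),
\]
where $P_i^{(j)}$ has degree $j$ in $X$. Let $\n^\perp\subseteq\g^*$ be the annihilator of $\n$. By Proposition \ref{prop:Y} we may fix a regular nilpotent element $Y$ of the dual lattice $\mf L^*$ with the following property:
\begin{equation}\label{eq:Y}
\text{the }P_i^{(j)}(Y;\,\cdot\,),\ 1\leq j\leq d_i,\text{ have no common zero on }(\n^\perp\otimes\overline{\mb Q}_p)\setminus\{0\}.
\end{equation}
For $n\geq a\geq2$, define a character of $K_n$, trivial on $K_{n+a}$, by
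\[
\chi_n(\exp u)=\psi(p^{-n-a}Y(u)).
\]
The integer $a$ will be fixed after the next two lemmas. The first says that these characters propagate to greater depth, uniformly in the representation.

\begin{lemm}\label{lem:prop}
There is an integer $\delta\geq1$ with the following property. For every large $a$ there is an $n_0$ such that, for all $n\geq n_0$, any smooth representation of $G(\Qp)$ over $\overline L$ which contains $\chi_n$ also contains $\chi_{n+2\delta}$.
\end{lemm}

\begin{proof}
By Kostant's theorem, the differential of $(P_1,\dots,P_\ell)$ at $Y$ is surjective, and its kernel is the tangent space to the orbit of $Y$. The implicit function theorem then gives a constant $c$ such that any $Y'\in\g^*$ close enough to $Y$ is $K_0$-conjugate to an element $Y''$ with
\[
v(Y''-Y)\geq\min_iv(P_i(Y'))-c.
\]
Choose $\delta\geq1$ with $2\delta\geq c$. By Jacobson--Morozov there is $\gamma\in G(\Qp)$ with $\gamma Y=p^{-2\delta}Y$. Put $n'=n+2\delta$.

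Let $f$ be a $\chi_n$-eigenvector. Then $\gamma f$ is an eigenvector for $\exp(p^n\gamma\mf L)$, with character $\psi(p^{-n'-a}Y)$. It is fixed by $K_{n+e}$ for some $e\geq2\delta$ independent of $n$. For $n\geq e$, the logarithm identifies $K_{n'}/K_{n+e}$ with the abelian group $p^{n'}\mf L/p^{n+e}\mf L$. So the $K_{n'}$-span of $\gamma f$ contains an eigenvector whose character agrees with $\psi(p^{-n'-a}Y)$ on $p^{n'}\mf L\cap p^n\gamma\mf L$.

The dual of an intersection of lattices is the sum of their duals. Hence this character can be written $\psi(p^{-n'-a}Y')$ with
\[
Y'\in Y+p^{a+2\delta}\gamma\mf L^*=p^{2\delta}\gamma(Y+p^a\mf L^*).
\]
The first expression shows that $Y'$ is close to $Y$ if $a$ is large. The second shows that $v(P_i(Y'))\geq2\delta+a$. So $Y'$ is $K_0$-conjugate to an element of $Y+p^a\mf L^*$. Since $K_0$ normalizes $K_{n'}$, a translate of our eigenvector has character $\chi_{n'}$.
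\end{proof}

\begin{lemm}\label{lem:isolated}
Let $a$ be large, in terms of $\mf L$ and $Y$ only. Let $\M$ have an infinitesimal character, and let $\xi$ be a point of $\M$. Suppose that
\[
\xi(h_i)=\psi(p^{-a}Y_i)\exp(X_i)\qquad(1\leq i\leq D)
\]
for some $X\in\n^\perp\otimes C$ with $v(X)\geq2$. Then $X=0$.
\end{lemm}

\begin{proof}
Suppose that $c=v(X)$ is finite. The constants implied below do not depend on $a$, $X$ or $C$.

We first lift $X$ to $\mbf B_C$. If $X_i=0$, put $\eta_i=1$. Otherwise write $X_i=p^kX'$ with $k\geq0$ and $2\leq v(X')<3$. Choose $\eta\in\oo_{C^\flat}$ with $\eta^\sharp=\exp X'$, and put $\eta_i=\eta^{p^k}$. We have $v_{\rm G}([\eta]-1)\geq1$, and hence $v_{\rm G}(\log[\eta])\geq1$. So $y=(\log[\eta_i])_i$ satisfies
\[
\theta(y)=X,\qquad v_{\rm G}(y)\geq c-2.
\]

Let $\epsilon=(\psi(p^{-l}))_l$ and $t=\log[\epsilon]$. Then $t\neq0$, $\theta(t)=0$, and $v_{\rm G}(t)$ does not depend on $C$. Since $(\epsilon_i/\eta_i)^\sharp=\psi(p^{-a}Y_i)$, we have $\epsilon_i/\eta_i=\epsilon^{Y'_i/p^a}$ for some $Y'\in Y+p^a\mf L^*$. Thus $p^a\mbf X_\xi=tY'+p^ay$.

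Let $P$ be one of the $P_i$, of degree $e$, and let $1\leq j\leq e$. By Theorem \ref{thm:nilp} we have $P(tY'+p^ay)=0$, that is,
\[
t^{e-j}\sum_{i\leq j}t^{j-i}p^{ai}P^{(i)}(Y';y)=-\sum_{i>j}t^{e-i}p^{ai}P^{(i)}(Y';y).
\]
As $v_{\rm G}$ is multiplicative, the sum on the left has valuation at least $(j+1)(a+c)-O(1)$. Its image under $\theta$ is $p^{aj}P^{(j)}(Y';X)$. Since $Y'\equiv Y$ modulo $p^a$, we obtain
\[
v\big(P^{(j)}(Y;X)\big)\geq jc+a-O(1)
\]
for all $P$ and $j$. But by \eqref{eq:Y} and the Nullstellensatz, there are $P$ and $j$ with $v(P^{(j)}(Y;X))\leq jc+O(1)$. For large $a$ this is a contradiction.
\end{proof}

We now fix $\delta$, $a$ and $n_0\geq a$ as in these lemmas. We assume that $L$ contains $\psi(p^{-a})$, and we put $r=v(\psi(p^{-a})-1)<1$.

\subsection{The finiteness theorem}

For $n\geq n_0$, let $\U_n$ be the completion of $U(\g_L)$ in which the ordered monomials $X^\alpha$ in the elements $X_i=p^nx_i$ form an orthogonal basis, with $v(X^\alpha)=2|\alpha|$. It is a Banach algebra in which
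\begin{equation}\label{eq:Ucomm}
v(uu'-u'u)\geq v(u)+v(u')+n.
\end{equation}
The map $\iota(k)=\chi_n(k)\exp(\log k)$ is a homomorphism $K_n\to\U_n^\times$. Its image spans a dense subalgebra, since $\log\iota(g_i^{p^n})=X_i$.

Let $\M$ be as in \S\ref{sec:iw}, and put $s=r/p^n$. The element $b'_i=g_i^{p^n}-1$ has $v_s(b_i')=r$ and has the same symbol as $b_i^{p^n}$. So $\gr\Lambda_R$ is finite over the subring generated by $\gr R^+$ and the symbols of the $b_i'$. It follows that there are finitely many $m_l\in\M$ such that every $m\in\M$ is a convergent sum
\begin{equation}\label{eq:gens}
m=\sum_{l,\beta}a_{l,\beta}\,m_l\,b'^\beta,\qquad a_{l,\beta}\in R^+,\quad v(a_{l,\beta})+v_s(m_l)+r|\beta|\geq v_s(m).
\end{equation}
Note also that $v(\iota(b_i'))\geq r$.

\begin{defi}
Let $\W_n(\M)$ be the separated completion of $\M\otimes_{\oo[K_n],\iota}(\U_n/\U_n\n)$ for the tensor product seminorm formed from $v_{r/p^n}$ and $v$. It is a Banach $R$-module, and $\mf t=\mf b/\n$ acts on it by right multiplication.
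\end{defi}

\begin{theo}\label{thm:finite}
If $\M$ has an infinitesimal character, then $\W_n(\M)$ is a finite $R$-module for all large $n$.
\end{theo}

\begin{proof}
We begin with the commutative limit. Let $\U_\infty=L\langle X_1/p^2,\dots,X_D/p^2\rangle$, and give $\Qp[\Gamma]\otimes_{\Qp}\U_\infty$ the tensor product seminorm formed from $w_r$ and the Gauss valuation. Let $\mf a$ be the ideal generated by the elements
\[
h_i\otimes1-1\otimes\psi(p^{-a}Y_i)\exp(X_i)\quad(\text{all }i),\qquad1\otimes X_i\quad(x_i\in\n).
\]
A bounded homomorphism from the quotient by $\mf a$ to a field $C$ is a pair $(\xi,X)$ as in Lemma \ref{lem:isolated}. So the $X_i$ vanish on the Berkovich spectrum of the quotient, and they have spectral radius zero by \cite[Theorem 1.3.1]{ber}. Hence there is an $e$ such that for each $\alpha$ with $|\alpha|=e$ we have a relation
\begin{equation}\label{eq:rel}
1\otimes X^\alpha\equiv\sum_jq_j\otimes u_j\pmod{\mf a},\qquad w_r(q_j)+v(u_j)>2e+1,
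\end{equation}
in which the sum is finite.

We transport these finitely many relations to level $n$. For $u\in\U_\infty$, let $u_n\in\U_n$ be the same series in ordered monomials. For $m\in\M$ and $u'\in\U_n$, consider the linear map
\[
q\otimes u\longmapsto mq_n\otimes u'u_n\in\W_n(\M).
\]
By \eqref{eq:asym}, \eqref{eq:Ucomm} and the defining relations of $\W_n(\M)$, the image of a fixed element of $\mf a$ has valuation at least $v_s(m)+v(u')+c_n$, where $c_n\to\infty$ does not depend on $m$ or $u'$. So \eqref{eq:rel} and the definition of $w_r$ show that, for all large $n$,
\begin{equation}\label{eq:gain}
v(m\otimes u'X^\alpha)\geq v_s(m)+v(u')+2e+1\qquad(|\alpha|=e).
\end{equation}

By \eqref{eq:gens}, any nonzero $\omega\in\W_n(\M)$ is a convergent sum of terms $a_{l,\beta}\,m_l\otimes X^\beta$, with $a_{l,\beta}\in R$ and
\[
v(a_{l,\beta})+v_s(m_l)+2|\beta|\geq v(\omega)-\tfrac12.
\]
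By \eqref{eq:gain}, the terms with $|\beta|\geq e$ add up to an element of valuation at least $v(\omega)+\frac12$. Successive approximation shows that the $m_l\otimes X^\beta$ with $|\beta|<e$ generate $\W_n(\M)$ over $R$.
\end{proof}

\subsection{Density of classical vectors}\label{sec:dense}

Let $\Pi$ be an admissible unitary Banach representation of $G(\Qp)$ over $L$. Let $M$ be the $\oo$-dual of its unit ball, with the right action $(mg)(f)=m(gf)$. \emph{We assume that $M$ is free over $\oo[[K_0]]$.} Thus $\Pi\cong\mc C(K_0,L)^k$, with $K_0$ acting by right translation.

Let $\T$ be a commutative $\oo$-algebra of $G(\Qp)$-equivariant endomorphisms of the unit ball. Let $\T_0\subseteq\T$ be a complete Noetherian local subalgebra with finite residue field, acting continuously on $M$. If $\mf m_0$ is its maximal ideal, then $(\Spf\T_0)^{\rm rig}$ is the union of the affinoids with rings
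\[
R_h=\T_0[\mf m_0^h/p]^\wedge[1/p].
\]
Some power of $\mf m_0$ carries $M$ into $M\cdot(\varpi,b_1,\dots,b_D)$. Hence, for a given $s$, the action of $\T_0$ on $M_s$ extends to $R_h$ for all large $h$.

For a dominant algebraic weight $\lambda$, consider the smooth representation
\[
\pi_\lambda=\varinjlim_n\Hom_{K_n}(V_\lambda,\Pi).
\]
Let $E_\lambda$ be its $\chi_{n_0}$-eigenspace, which is finite-dimensional. Let $\mc C$ be the Banach space of functions on $K_0$ which are rigid analytic on the cosets of $K_{n_0+a}$. The image of any element of $E_\lambda$ lies in $\mc C^k\subseteq\Pi$. Let $s<1/(p^{n_0+a}(p-1))$. By Amice's theorem, $M_s$ pairs continuously with $\mc C^k$. The pairing separates the elements of $M_s$, since $\mc C$ contains the Mahler basis. In particular, if $R_h$ acts on $M_s$, then it acts on every $E_\lambda$.

We regard $U(\mf t_L)$ as a $Z$-algebra by reduction modulo $U(\g_L)\n$. It is free of rank $|W|$. Fix a basis $c_1=1,c_2,\dots,c_{|W|}$, viewed as polynomials on $\mf t_L^*$. The presence of the $c_i$ in the next lemma is what will give us every weight in a Weyl orbit.

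\begin{lemm}\label{lem:dense}
Let $\mu_1,\dots,\mu_{|W|}\in M_s$. Suppose that for every regular dominant $\lambda$, the element $\sum_ic_i(\lambda)\mu_i$ kills the images of all elements of $E_\lambda$. Then every $\mu_i$ is zero.
\end{lemm}

\begin{proof}
Restrict to one of the $k$ coordinates and one coset of $K=K_{n_0}$, and twist by $\chi_{n_0}$. The $\mu_i$ become continuous functionals on the space $\mc C(K)$ of functions on $K$ which are rigid analytic on the cosets of $K_{n_0+a}$. The hypothesis says that $\mu(\lambda)=\sum c_i(\lambda)\mu_i$ kills the matrix coefficients of $V_\lambda$, for $\lambda$ regular dominant. In logarithmic coordinates one sees that $K\mb K_{n_0+a}$ is a Weierstrass domain in $G^{\rm an}$. So $\oo(G)$ is dense in $\mc C(K)$, and it suffices to show that the $\mu_i$ kill $\oo(G)$.

Let $\bar N$ be opposite to $N$. For \emph{any} algebraic weight $\lambda$ and any $\phi\in\oo(\bar N)$, define a function on the big cell $\bar NB$ by
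\[
f_{\lambda,\phi}(g'g'')=\phi(g')\lambda(g'')\qquad(g'\in\bar N,\ g''\in B).
\]
These are exactly the highest weight vectors of weight $\lambda$ in $\oo(\bar NB)$. Put $\oo_\lambda=\sum_\phi U(\g_L)f_{\lambda,\phi}$. If $\mathrm{Ver}(\lambda)$ denotes the Verma module, then evaluation at $1$ identifies $\Hom_\g(\mathrm{Ver}(\lambda),\oo(\bar NB))$ with the graded dual of $\mathrm{Ver}(\lambda)$. Consequently an embedding $\mathrm{Ver}(\lambda')\subseteq\mathrm{Ver}(\lambda)$ gives an inclusion $\oo_{\lambda'}\subseteq\oo_\lambda$.

The function $\Delta=f_{2\rho,1}$ is regular on $G$ and vanishes exactly off the big cell. As $\mf L$ is small, $\Delta\equiv1$ modulo $p$ on $\mb K_0$. So for $u\in U(\g_L)$ we have
\begin{equation}\label{eq:limit}
uf_{\lambda\pm2p^j\rho,\phi}=u\big(\Delta^{\pm p^j}f_{\lambda,\phi}\big)\longrightarrow uf_{\lambda,\phi}\quad\text{in }\mc C(K)\text{ as }j\to\infty.
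\end{equation}
With the plus sign and $j$ large, the weight $\lambda+2p^j\rho$ is regular dominant and $f_{\lambda+2p^j\rho,\phi}$ is regular on $G$. The left side is then a matrix coefficient of $V_{\lambda+2p^j\rho}$. Hence $\mu(\lambda)$ kills $\oo_\lambda$ for every algebraic $\lambda$.

Let $\lambda$ be dominant, and let $w_0$ be the longest element of $W$. Then $\mathrm{Ver}(w_0\cdot\lambda)$ embeds in $\mathrm{Ver}(w\cdot\lambda)$ for all $w\in W$, so every $\mu(w\cdot\lambda)$ kills $\oo_{w_0\cdot\lambda}$. The $w\cdot\lambda$ are $|W|$ distinct points over one character of $Z$, so the matrix $(c_i(w\cdot\lambda))$ is invertible. Thus each $\mu_i$ kills $\oo_{w_0\cdot\lambda}$. By \eqref{eq:limit} with the minus sign, each $\mu_i$ kills $\oo_\lambda$ for every algebraic $\lambda$. The sum of these spaces contains $\oo(G)$.
\end{proof}

\subsection{Results}\label{sec:results}

Keep the assumptions of \S\ref{sec:dense}, and add the following one.
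\begin{enumerate}
\item[(Z)] There is a homomorphism $\zeta:Z\to\oo((\Spf\T_0)^{\rm rig})$ such that every $z\in Z$ acts on $M_s$ as $\zeta(z)$, for all small $s$.
\end{enumerate}
Fix $x:\T\to L$ with $\Pi[x]\neq0$, and fix $\lambda\in\mf t_L^*$ whose Verma module has infinitesimal character $\zeta_x$.

The largest $p$-torsion-free quotient $M_x$ of $M$ on which $\T$ acts through $x$ is nonzero. By Lemma \ref{lem:basis}, we may fix a small $s$ with $(M_x)_s\neq0$. Then fix $R=R_h$ acting on $M_s$, and put
\[
\mbf R=(R\otimes_{\T_0}\T)\otimes_ZU(\mf t_L).
\]
By continuity, $R$ acts on $(M_x)_s$ through a character extending $x|_{\T_0}$. So $(x,\lambda)$ is a character of $\mbf R$. The ring $\mbf R$ also acts on each $E_{\lambda'}$, with $\mf t$ acting through $\lambda'$.

\begin{lemm}\label{lem:closure}
If $\tau\in\mbf R$ kills $E_{\lambda'}$ for all regular dominant $\lambda'$, then $\tau(x,\lambda)=0$.
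\end{lemm}

\begin{proof}
Write $\tau=\sum\tau_i\otimes c_i$. For $m\in M$, Lemma \ref{lem:dense} applies to $\mu_i=m\tau_i$. So each $\tau_i$ kills $M_s$, and hence its nonzero quotient $(M_x)_s$. Thus $\tau_i(x)=0$.
\end{proof}

Let $\M$ be the largest $p$-torsion-free quotient of $M\otimes_{\oo[[K_0]]}\Lambda_R$ on which the two actions of $\T_0$ agree. Each $\zeta(z)$ is a limit of elements of $\T_0[1/p]$, simultaneously in all the rings $R_{h'}$. So (Z) implies that $\M$ has infinitesimal character $\zeta$. By Theorem \ref{thm:finite} we may fix a large $n\equiv n_0\pmod{2\delta}$ for which $\W=\W_n(\M)$ is finite over $R$. Elements of $U(\g)$ pass across the tensor sign in $\W$ by continuity, so $\mbf R$ acts on $\W$. Let $S_0$ be the image of $\mbf R$ in $\End_R(\W)$. It is an affinoid algebra.

We record how functionals on $\W$ and vectors in $\Pi$ correspond.

\medskip

(a) Let $S$ be a quotient of $S_0$, and let $\Phi:\W\to S$ be $\mbf R$-linear. The continuous map $f_\Phi:M\to S$ given by $m\mapsto\Phi(m\otimes1)$ is a family of vectors of $\Pi$ parametrized by $\Sp S$. It determines $\Phi$, because $M\otimes1$ generates a dense $R$-submodule of $\W$. For $g\in K_{n+a}$ we have
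\[
f_\Phi(mg)=\Phi(m\otimes\exp(\log g)).
\]
So the family is rigid analytic for $\mb K_{n+a}$ and is killed by $\n$. The algebras $\T$ and $\mf t$ act on it through their maps to $S$.

\medskip

(b) Let $\mf a\subseteq R$ be an ideal of finite codimension. Let $\pi\subseteq\pi_{\lambda'}$ be the subrepresentation killed by the preimage of $\mf a$ in $\T_0$. It is an $\mbf R$-module, since $\T_0[1/p]$ surjects onto $R/\mf a$. Let $v_{\lambda'}\in V_{\lambda'}$ be a highest weight vector. For a $\chi_n$-eigenvector $\phi\in\pi$, put
\[
\Phi_\phi(a'm\otimes u)=m\big((a'\phi)(uv_{\lambda'})\big)\qquad(a'\in R,\ m\in M,\ u\in\U_n).
\]
Here $\U_n$ acts on $V_{\lambda'}$ because $\mf L$ preserves a lattice in it. We have $k\phi(uv_{\lambda'})=\phi(\iota(k)uv_{\lambda'})$ for $k\in K_n$, so the formula respects the relations defining $\W$. It is bounded by \eqref{eq:gens}. The map $\phi\mapsto\Phi_\phi\in\Hom_L(\W,L)$ is injective and $\mbf R$-linear.

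\begin{prop}\label{prop:support}
The action of $\mbf R$ on each $E_{\lambda'}$ factors through $S_0$, and so does the character $(x,\lambda)$.
\end{prop}

\begin{proof}
Let $\tau\in\mbf R$ kill $\W$. Apply (b) with $\mf a$ the annihilator of $E_{\lambda'}$ in $R$. It shows that the smooth representation $\tau\pi$ does not contain $\chi_n$. By Lemma \ref{lem:prop} it does not contain $\chi_{n_0}$, so $\tau E_{\lambda'}=0$. The second assertion now follows from Lemma \ref{lem:closure}.
\end{proof}

\begin{theo}\label{thm:local}
Let $G$ be quasi-split over $\Qp$, let $\Pi$ and $\T_0\subseteq\T$ be as in \S\ref{sec:dense}, and assume {\rm (Z)}. Suppose that $\Pi[x]\neq0$ and that $\mathrm{Ver}(\lambda)$ has infinitesimal character $\zeta_x$. Then $\Pi[x]$ contains a nonzero locally analytic vector on which $\mf b$ acts through $\lambda$.
\end{theo}

\begin{proof}
The module $\W$ is finite and faithful over $S_0$, so its fibre at the point $(x,\lambda)$ of $\Sp S_0$ is nonzero. Apply (a) to a nonzero functional on this fibre.
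\end{proof}

\section{The Eichler--Shimura map}\label{sec:es}

We return to the setting of \S\ref{sec:main}, and assume (H1)--(H3). Take $K_0$ small enough for (H1) to apply. The $\mf m$-part of the completed chain complex is a perfect complex over $\oo[[K_0]]$, and by (H1) its minimal resolution lies in degree $d$. Hence $M$ is free. Moreover, for a finite free $\oo$-module $V^+$ with a continuous action of $K_n$, we have
\begin{equation}\label{eq:HS}
H^d(X_{K^pK_n},V^+)_{\mf m}=(\Pi^+\otimes V^+)^{K_n},
\end{equation}
where $\Pi^+$ is the unit ball. In particular, our two definitions of $\pi_\lambda$ agree.

By (H1) again, $\pi_\lambda$ consists of interior cohomology. For regular $\lambda$ it is therefore cuspidal, and semisimple under $\T$ and $G(\Qp)$. So (H2) shows that $z-\zeta(z)$ kills the images of all elements of $E_\lambda$. Lemma \ref{lem:dense}, with $\mu_1=m(z-\zeta(z))$ and the other $\mu_i$ zero, gives (Z). Thus all of \S\ref{sec:results} applies.

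\subsection{Overconvergent forms}

Let $\mc X_n$ be the good reduction locus in the adic Shimura variety of level $K^pK_n$ over $\Cp$. Let $\mc X_\infty\sim\varprojlim\mc X_n$ be the perfectoid Shimura variety. Choose the Hodge--Tate parabolic $Q\subseteq G_L$ so that it contains $B_L$, and let $U$ be its unipotent radical. Let $\mc T_n\to\mc X_n$ be the $Q/U$-torsor defining automorphic vector bundles.

By \cite{sch2} and \cite[\S2]{cs}, there is a $G(\Qp)$-equivariant period map $\pi_{\HT}:\mc X_\infty\to Q\backslash G$, invariant under the Hecke correspondences away from $p$. The pullback of the torsor $U\backslash G$ along it is $\mc T_\infty$; here we use $\psi$ to trivialize Tate twists. So we have an equivariant map
\[
\tilde\pi:\mc T_\infty\longrightarrow U\backslash G.
\]
Let $\mb D_n$ be the image of $\mb K_n$ in $U\backslash G$. The quasi-compact open set $\tilde\pi^{-1}(\mb D_n)$ is stable under $K_n$, so it is the preimage of a quasi-compact open set $\mc T_n^\circ\subseteq\mc T_n$. Put
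\[
\mc H_n=H^0(\mc T_n^\circ,\Omega^d_{\mc X_n}),
\]
where we omit the pullback from the notation. This is a Banach space with continuous actions of the spherical Hecke operators and of $\mf q/\mf u$, the latter by the left regular representation.

\begin{defi}\label{def:oc}
An \emph{overconvergent automorphic form of weight} $\lambda\in\mf t_L^*$ is an element of some $\mc H_n$ on which $\mf b$ acts through $\lambda$.
\end{defi}

For a Shimura curve, $\tilde\pi$ is described by the fundamental period $\mf z$ and the section $\mf s$ of \cite[\S2.4]{chj}. We then recover the sections of $\omega^\dagger_\kappa\otimes\Omega^1$ considered there, with $K_0(p)$ replaced by $K_n$. In general the $\mc T_n^\circ$ are the reductions of the automorphic torsor used in \cite{aip,bp}, taken at deeper level.

\begin{lemm}\label{lem:comp}
The set $\mc T_n^\circ$ has points over every connected component of $X_{K^pK_n,\Cp}$.
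\end{lemm}

\begin{proof}
Every component has a CM point, and this lifts to $\mc X_\infty$. Let $G^{\rm sc}$ be the simply connected cover of the derived group. Then $G^{\rm sc}(\Qp)$ preserves the components at infinite level. It is Zariski dense in $G^{\rm sc}$, so it moves the period of our point into the open cell $Q\backslash Q\bar N$. Powers of the value at $p$ of a regular cocharacter then contract the period towards the base point. The image of $\mb D_n$ in $Q\backslash G$ is a neighbourhood of that point.
\end{proof}

\subsection{Construction of the map}

For dominant $\lambda$, let $\mc V_\lambda$ be the automorphic bundle attached to the irreducible representation $(V_\lambda^{\mf u})^\vee$ of $Q/U$. Work on the pro-Kummer \'etale site of a smooth toroidal compactification $X^{\rm tor}$, and let $\nu$ be the projection to the analytic site. The Hodge--Tate filtration of $V_\lambda^\vee\otimes\widehat\oo$ has last quotient $\mc V_\lambda\otimes\widehat\oo$ (\cite{cs,rc2}). We also have the primitive comparison theorem and the identity $R^j\nu_*\widehat\oo=\Omega^j_{\log}(-j)$ (\cite{sch1,dllz}). Together these give a map
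\[
\HT:\pi_\lambda\otimes\Cp\longrightarrow\varinjlim_{K_p}H^0(X^{\rm tor}_{\Cp},\mc V_\lambda\otimes\Omega^d_{\log})_{\mf m},
\]
equivariant for the Hecke operators and $G(\Qp)$. Its target is the space of holomorphic forms meant in (H3).

This map is surjective, as in Faltings's Hodge--Tate decomposition. Indeed, the other graded pieces of the filtration carry strictly larger Tate twists than the last one, and $R^j\nu_*$ lowers the twist by $j\leq d$. So the target carries the smallest twist which occurs. Every differential or connecting map out of it lands in a space with strictly larger twists, and vanishes by Tate's theorem.

Let $\mc A_n=\oo(\mb D_n)$, and let $\Pi_n=(\Pi\ctens\mc A_n)^{K_n}$. Sending $f$ to the function $g\mapsto g^{-1}f$ identifies the $\mb K_n$-analytic vectors of $\Pi$ killed by $\mf u$ with $\Pi_n$.

\begin{prop}\label{prop:ES}
For large $n$ there is a continuous $L$-linear map $\ES:\Pi_n\to\mc H_n$, equivariant for $\mf q$ and the spherical Hecke operators, with the following property. If $\phi\in\pi_\lambda^{K_n}$ and $\HT(\phi)\neq0$, then $\ES(\phi(v_\lambda))\neq0$.
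\end{prop}

\begin{proof}
The variety $U\backslash G$ is quasi-affine, so for large $n$ the polydisc $\mb D_n$ has a system of coordinates in $\oo(U\backslash G)$. Thus the finite-dimensional $G$-stable subspaces $V\subseteq\oo(U\backslash G)$ have dense union in $\mc A_n$. A basis of $M$ over $\oo[[K_n]]$ gives $\Pi_n\cong\mc A_n^k$. So the spaces $(\Pi\otimes V)^{K_n}\cong V^k$ have dense union in $\Pi_n$.

Let $V^+$ be the set of elements of $V$ bounded by $1$ on $\mb D_n$. Pullback of functions along $\tilde\pi$ is $K_n$-equivariant, so it defines a map of sheaves $V^+\to\widehat\oo^+$ on the pro-\'etale site of $\mc T_n^\circ$. Using \eqref{eq:HS}, we obtain
\[
(\Pi^+\otimes V^+)^{K_n}\longrightarrow H^d_{\text{pro\'et}}(\mc T_n^\circ,\widehat\oo^+)\longrightarrow H^0(\mc T_n^\circ,\Omega^d_{\mc T_n^\circ}).
\]
The second arrow does not depend on $V$, and its image is bounded. To see the latter, cover $\mc T_n^\circ$ by finitely many affinoids with toric charts. On each of them, $H^d(\widehat\oo^+)$ agrees with a lattice in $\Omega^d$ up to bounded torsion (\cite[Lemmas 5.5 and 5.6]{sch1}; cf.\ \cite[\S6.2]{chj}). Our maps are therefore compatible and uniformly bounded as $V$ varies, and they extend to a continuous map $\ES$ on $\Pi_n$.

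Now $\oo(U\backslash G)=\bigoplus_\lambda V_\lambda^{\mf u}\otimes V_\lambda^\vee$. So the dense subspace is spanned by the vectors $\phi(v_0)$ with $\phi\in\pi_\lambda^{K_n}$ and $v_0\in V_\lambda^{\mf u}$. For such a vector, the map of sheaves above is the Hodge--Tate quotient $V_\lambda^\vee\to\mc V_\lambda\otimes\widehat\oo$, followed by the tautological trivialization on $\mc T_n$ and by pairing with $v_0$. Hence
\[
\ES(\phi(v_0))=\langle\HT(\phi),v_0\rangle|_{\mc T_n^\circ}.
\]
By continuity, this formula shows that $\ES$ lands in the closed subspace $\mc H_n$ and is equivariant.

Finally, suppose that $\HT(\phi)\neq0$. Since $V_\lambda^{\mf u}$ is irreducible, $\langle\HT(\phi),v_\lambda\rangle$ is a nonzero section on the torsor over some connected component of the Shimura variety. That torsor is smooth and connected, and it meets $\mc T_n^\circ$ by Lemma \ref{lem:comp}. So the restriction to $\mc T_n^\circ$ is nonzero.
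\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We do not know that $\ES$ is nonzero on the vector provided by Theorem \ref{thm:local}, so we argue in families. Let $n$, $\W$ and $S_0$ be as in \S\ref{sec:results}, with $n$ large enough for Proposition \ref{prop:ES}. We use the map $\ES$ at level $n+a$.

Call a point of $\Sp S_0$ \emph{classical} if it occurs in some $E_{\lambda'}$ with $\lambda'$ regular dominant. The action of $S_0$ on these spaces is semisimple, so a function vanishing at all classical points kills all of them. By Lemma \ref{lem:closure} and Proposition \ref{prop:support}, the point $(x,\lambda)$ lies in the Zariski closure of the classical points. Let $\Sp S$ be an irreducible component of this closure containing $(x,\lambda)$, with its reduced structure. Classical points are Zariski dense in $\Sp S$. So we may choose one, say $y$, of weight $\lambda'$ and with residue field $L'$, near which $\W\otimes_{S_0}S$ is free.

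The $y$-eigenspace of $\pi_{\lambda'}\otimes L'$ contains $\chi_{n_0}$. By Lemma \ref{lem:prop}, it contains $\chi_n$. By (H3), so does the corresponding eigenspace of holomorphic forms. Since $\HT$ is surjective and its source is semisimple, there is a $\chi_n$-eigenvector $\phi$ in the $y$-eigenspace with $\HT(\phi)\neq0$.

By (b), the vector $\phi(v_{\lambda'})$ comes from an $\mbf R$-linear map $\W\to L'$. By freeness at $y$, this map lifts to $\Phi:\W\to S$. By (a), $\Phi$ gives an element $f_\Phi\in\Pi_{n+a}\ctens_LS$ which specializes to $\phi(v_{\lambda'})$ at $y$. Put
\[
\mbf F=\ES(f_\Phi)\in\mc H_{n+a}\ctens_LS.
\]
By Proposition \ref{prop:ES}, its specialization at $y$ is nonzero. The Hecke operators and $\mf b$ act on $\mbf F$ through their maps to $S$.

Choose an orthonormal basis of $\mc H_{n+a}$ over $L$, for an equivalent norm. Let $I\subseteq S$ be the ideal generated by the coordinates of $\mbf F$. It is nonzero and closed, and $\mbf F\in\mc H_{n+a}\ctens_LI$. By Nakayama's lemma there is a nonzero $S$-linear map $I\to L$, where $S$ acts on $L$ through $(x,\lambda)$. This map is continuous, and it does not kill all the coordinates of $\mbf F$. Applying it to $\mbf F$ gives a nonzero element of $\mc H_{n+a}$ of weight $\lambda$ with Hecke eigenvalues $x$. \qed

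\subsection{Examples}\label{sec:ex}

Call $\mf m$ \emph{generic} if its Satake parameter at some odd prime $\ell\neq p$ of hyperspecial level is generic in the sense of \cite{yz}. Suppose that $\mf m$ is generic and that $p$ exceeds the Coxeter numbers of the simple factors of $G^{\rm ad}$. The main theorem of \cite{yz}, which extends \cite{cs}, then says that $H^i(X_K,\mb F)_{\mf m}=0$ for $i<d$ and that $H^i_c(X_K,\mb F)_{\mf m}=0$ for $i>d$.

\medskip

\textbf{Simple unitary varieties.} Let $G$ be a unitary similitude group attached to a division algebra of degree $n<p$ over a CM field containing an imaginary quadratic field, with any signature. Assume that $G_{\Qp}$ is quasi-split and that $\mf m$ is generic. The variety is compact, so (H1) holds. The $n$-dimensional Galois representations and the similitude characters of classical points interpolate to pseudocharacters, whose values generate a Noetherian ring $\T_0$. Their Sen polynomials give $\zeta$ (\cite{dps,pq}), which is (H2). Kottwitz \cite{kot} proved that the automorphic multiplicity is constant on a discrete series packet, which is (H3).

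\medskip

\textbf{Siegel varieties.} Let $G=\mathrm{GSp}_{2g}$ with $p>2g$. Here we rely on Arthur's classification \cite{art}. Assume that $\mf m$ is generic and that its $(2g+1)$-dimensional residual Galois representation is absolutely irreducible. Eigensystems in the boundary come from proper Levi subgroups, so they have reducible representations by \cite{sch2}. Thus (H1) holds. We get (H2) as before, from the standard representation and the central character. Finally, the parameter of a classical point is simple, so all members of its global packet occur with the same multiplicity (\cite{art,xu}). This is (H3).

\medskip

In both cases, Theorem \ref{thm:main} shows that every eigensystem in $\widetilde H^d(K^p,L)_{\mf m}$ comes from an overconvergent eigenform.

\section{Appendix}

We construct the element $Y$ used in \S\ref{sec:hw}. The polynomials $P_i^{(j)}(Y;\,\cdot\,)$ are those of Mishchenko and Fomenko, and their common zeros form a fibre of the nilpotent bicone studied in \cite{cm}. The argument below adapts the proof that the global nilpotent cone is isotropic (\cite{gin}).

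\begin{prop}\label{prop:Y}
If $G$ is quasi-split over $\Qp$, there is a regular nilpotent $Y\in\g^*$ satisfying \eqref{eq:Y}.
\end{prop}

\begin{proof}
Identify $\g^*$ with $\g$ by an invariant form, so that $\n^\perp=\mf b$. Start with any $\Qp$-rational regular nilpotent $Y$, and work over $\overline{\mb Q}_p$. The common zero set of the $P_i^{(j)}(Y;\,\cdot\,)$ is the cone
\[
C_Y=\{X\mid Y+uX\text{ is nilpotent for all scalars }u\},
\]
and it consists of nilpotent elements. Let $\mc B$ be the flag variety. View $T^*\mc B$ as the set of pairs $(X,\mf b')$ with $X\in\mf b'$ nilpotent, and let $\vartheta$ be its Liouville form. Let $\Sigma\subseteq T^*\mc B$ be the preimage of $C_Y$. We claim that $\dim\Sigma\leq\dim\mc B$.

Let $\Sigma'\subseteq\Sigma$ be smooth, irreducible and locally closed. The element $Y+uX$ is regular on an open subset of $\Sigma'\times\mb A^1$ containing $\Sigma'\times\{0\}$, and there it lies in a unique Borel subalgebra $\beta_u$. The rational map $\beta:\Sigma'\times\mb P^1\dashrightarrow\mc B$ is defined outside codimension two. After shrinking $\Sigma'$, it is a morphism. We obtain maps $\Sigma'\to T^*\mc B$ given by
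\[
f_u=(Y+uX,\beta_u),\qquad f_\infty=(X,\beta_\infty).
\]

Fix a tangent vector $\eta$ to $\Sigma'$. The function
\[
u\longmapsto(f_u^*\vartheta)(\eta)=\langle Y+uX,\partial_\eta\beta_u\rangle
\]
is regular on $\mb A^1$. It has at most a simple pole at $\infty$, with leading coefficient $(f_\infty^*\vartheta)(\eta)$. It vanishes at $0$, because $f_0$ is constant. So $f_u^*\vartheta=u\,f_\infty^*\vartheta$, and hence
\[
f_u^*d\vartheta=u\,f_\infty^*d\vartheta.
\]
The left side vanishes to second order at $u=0$, again because $f_0$ is constant. Therefore $f_\infty^*d\vartheta=0$.

The inclusion of $\Sigma'$ and the map $f_\infty$ together define a map to the Steinberg variety $T^*\mc B\times_\g T^*\mc B$. Up to a sign in one factor, this variety is the union of the conormal bundles of the finitely many $G$-orbits in $\mc B\times\mc B$ (\cite[\S3.3]{cg}). After shrinking again, $\Sigma'$ maps into one of them, so the two pullbacks of $\vartheta$ to $\Sigma'$ agree. Thus $d\vartheta$ vanishes on $\Sigma'$, and the claim follows.

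The nonzero fibres of $\Sigma\to\mc B$ are cones of positive dimension. By the claim, $C_Y\cap\mf b'=\{0\}$ for all $\mf b'$ in a dense open subset of $\mc B$. The $G(\Qp)$-orbit of $\mf b$ is Zariski dense, so it meets this subset. Replacing $Y$ by a $G(\Qp)$-conjugate gives $C_Y\cap\mf b=\{0\}$. This property is unaffected by scaling $Y$ into $\mf L^*$.
\end{proof}

\end{document}
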